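\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Var}{\mathbf{V}}
\newcommand{\Norm}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ave}{\operatorname*{ave}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\AV}{A\!V}
\newcommand{\eps}{\epsilon}
\newcommand{\bt}{\tilde\beta}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\medskip\noindent\textbf{Proof:} }
\newcommand{\done}{\hfill$\square$\medskip}

\title{Models as Approximations in High Dimensions:\\
The Range of Root-$N$ Inference in Linear Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Model-robust inference for regression slopes rests on a central limit theorem with sandwich variance. For OLS this theorem can fail once the number $d$ of regressors exceeds $\sqrt N$. Bias corrections are known to restore it when $d\log^2N=o(N)$. We determine how far root-$N$ inference extends. Let $K$ bound the kurtosis of all linear combinations of the regressors. (1)~Under a mild bound on their condition number, an explicit estimator is root-$N$ consistent whenever $d/N$ stays below $3/K$. Under uniform integrability it is also asymptotically normal and yields asymptotically exact confidence intervals. (2)~The constant $3/K$ cannot be improved by any estimator. (3)~The limiting variance has a closed form. It consists of an inflated sandwich and a second term that is due to nonlinearity alone. (4)~With no bound on the condition number, the same conclusions hold for $d\le c_KN$, and the usual sandwich variance is attained for every $d=o(N)$.

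\medskip\noindent\emph{Key words and phrases:} Misspecification, projection parameter, sandwich variance, proportional asymptotics, $U$-statistics.
\end{abstract}

\section{Introduction}

Suppose a linear equation is fitted to $N$ iid observations $(X_i,Y_i)$, with $X_i\in\mathbb R^d$, and nothing is assumed about the shape of the response surface. The target is then $\beta=\Sigma^{-1}\E[XY]$, where $\Sigma=\E[XX']$. For fixed $d$ the OLS estimate obeys White's (1980) central limit theorem (CLT):
\begin{equation}\label{eq:white}
\sqrt N\,(\hat\beta-\beta)\ \longrightarrow\ \Norm\big(0,\ \Sigma^{-1}\,\E[\delta^2XX']\,\Sigma^{-1}\big),\qquad \delta=Y-\beta'X .
\end{equation}
Buja et al.\ (2019, Proposition~7) refine \eqref{eq:white} into three CLTs. One is for the total error, one for the part caused by noise, and one for the part caused by nonlinearity acting on random regressors.

These statements do not survive when $d$ grows quickly. Nonlinearity can give a contrast $c'\hat\beta$ a bias of order $d/N$, which overtakes the standard error at $d\approx\sqrt N$. One must therefore change the estimator, and the question becomes: \emph{for which $d$ is root-$N$ inference about $c'\beta$ possible at all?}

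Our first aim is to answer this question. If linear combinations of the regressors have kurtosis at most $K$, the boundary lies at
\[
d/N=3/K .
\]
Below it, all three CLTs hold for the estimator of Section~\ref{sec:est}, provided the condition number of $\Sigma$ is at most a small power of $N$ (Section~\ref{sec:clt}). At or above it, no estimator attains the root-$N$ rate (Section~\ref{sec:lower}). For $K=3$, the Gaussian value, the range is all of $\limsup d/N<1$.

A second aim is to identify the variance that replaces the sandwich when $d$ is proportional to $N$, and to estimate it consistently (Section~\ref{sec:clt}).

A third aim is to dispense with the restriction on the condition number (Section~\ref{sec:pilot}). This lowers the constant $3/K$, but it has no asymptotic cost when $d=o(N)$.

The admissible dimension has been raised several times. Kuchibhotla, Rinaldo and Wasserman (2020) treat OLS for $d=o(N^{1/2})$, and Chang, Kuchibhotla and Rinaldo (2023) reach $d=o(N^{2/3})$ by removing the leading bias, both up to logarithms. Agrawalla, Balasubramanian and Ghosal (2025) obtain a CLT for stochastic gradient descent when $N\ge d^{1+\eps}$. Higher order influence function estimators of related bilinear forms cover $d\lesssim N/\log^3N$ for bounded data (Liu et al.\ 2017; Liu et al.\ 2026). The closest work, and the widest range known to us, is that of Chang and Kuchibhotla (2026), who need fourth moments and $d\log^2(eN)=o(N)$. Proportional dimensions have been treated under more structure: nearly correct specification in Cattaneo, Jansson and Newey (2018), and a correct linear model with linearly transformed iid regressors and $d>N$ in Lu (2026).

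The idea of correcting bias by $U$-statistics of growing order is borrowed. It goes back to Robins et al.\ (2008) and is used by Kong and Valiant (2018), Zhou, Li and Zhang (2021), Chen, Liu and Mukherjee (2024), and Chang and Kuchibhotla (2026). The variance of the term of order $j$ is a sum over $j!$ permutations. Bounding all summands alike loses powers of $\log N$. The main new step, Lemma~A.2, shows that under a kurtosis bound \emph{only two permutations matter}, and it gives their exponential rate with the exact constant.

All proofs are in the Appendix.

\section{The Population Framework}\label{sec:pop}

The distribution of $(X,Y)$, the dimension $d$ and the contrast $c$ may all depend on $N$. One regressor may be the constant $1$. We assume that $X$ and $Y$ are square integrable and that $\Sigma$ is invertible. With $\mu(X)=\E[Y|X]$, the population residual splits into \emph{noise} and \emph{nonlinearity}:
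\[
\delta=\eps+\eta,\qquad \eps=Y-\mu(X),\qquad \eta=\mu(X)-\beta'X .
\]
For a fixed constant $K$ and all $u\in\mathbb R^d$ we assume
\begin{align}
\E[(u'X)^4]&\le K\,(u'\Sigma u)^2, \tag{A1}\\
\E[\delta^2(u'X)^2]&\le u'\Sigma u. \tag{A2}
\end{align}
The constant $1$ in (A2) only fixes the unit of $Y$, and the estimator does not use it. We also scale the contrast so that $c'\Sigma^{-1}c=1$. The effective aspect ratio is
\begin{equation}\label{eq:gamma}
\boxed{\ \gamma=D/N,\qquad D=K(d+2)/3 .\ }
\end{equation}

For normal limits we add one of the following conditions. Uniform integrability is understood over $N$ and over all $u$ with $u'\Sigma u=1$.
\begin{itemize}
\item[(U1)] The variables $(u'X)^4$ and $\delta^2(u'X)^2$ are uniformly integrable.
\item[(U2)] $d/N\to0$, and the variables $\delta^2(c'\Sigma^{-1}X)^2$ are uniformly integrable.
\end{itemize}
Bounded moments of some order above four for $u'X$ and $\delta$ imply (U1). No independence among the regressors is assumed, and no bound on leverages.

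\section{Estimation by Averaging over Orderings}\label{sec:est}

Divide the sample into an even number $M$ of blocks of size $\ell=N/M$. If $M=o(N)$, discarding a remainder does not affect the limits below. Let $\hat\Sigma_k$ and $\hat\Gamma_k$ be the means of $X_iX_i'$ and $X_iY_i$ over block $k$. Given a symmetric matrix $W$ and a starting value $b_\emptyset$, define for sets $S$ of blocks
\begin{equation}\label{eq:est}
\boxed{\ b_S=\ave_{k\in S}\Big\{b_{S\setminus k}+W\big(\hat\Gamma_k-\hat\Sigma_k\,b_{S\setminus k}\big)\Big\},\qquad \bt=\ave_{|S|=m}b_S .\ }
\end{equation}
Thus $\bt$ results from $m$ gradient steps for least squares, each on a new block, averaged over all choices and orderings of the blocks. Because no block is used twice, the bias decays geometrically in $m$. A single ordering can be very unstable, since a block may hold far fewer than $d$ observations. The averaging removes this instability.

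To estimate $N\,\Var[c'\bt]$ we use the unbiased variance estimator for $U$-statistics of Wang and Lindsay (2014):
\begin{equation}\label{eq:vhat}
\boxed{\ \hat v=N\Big\{(c'\bt)^2-\ave_{|S|=|S'|=m,\ S\cap S'=\emptyset}(c'b_S)(c'b_{S'})\Big\}.\ }
\end{equation}

Suppose $\limsup\gamma<1$. Fix $q<1$ with $\limsup\gamma<q^5$, fix $\alpha\ge0$, and put $L=(\alpha+2)/(1-q)$. The tuning requirements are as follows.
\begin{itemize}
\item[(A3)] $W$ and $b_\emptyset$ are nonrandom. The eigenvalues of $\Sigma W$ lie in $[1/\kappa,1]$, and $\|\Sigma^{1/2}(b_\emptyset-\beta)\|\le N^\alpha$. Moreover
\[
m\ge L\kappa\log N,\qquad m=o(N^{1/12}),\qquad M\ge Lm .
\]
\end{itemize}
For example, let the eigenvalues of $\Sigma$ lie in $[N^{-1/30},N^{1/30}]$ and let $\|\beta\|$ grow at most polynomially. Then $W=N^{-1/30}I$, $b_\emptyset=0$, $m=\lceil N^{1/13}\rceil$ and $M=2m^2$ satisfy (A3) for large $N$, whatever $K$ and $q$ are.

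If $\kappa$ is bounded, one may take $M=O(\log N)$. There are then polynomially many sets $S$, so \eqref{eq:est} and \eqref{eq:vhat} are computable in polynomial time. This use of blocks is the color-coding device of Alon, Yuster and Zwick (1995).

Let $\bt(\mathbf X)$ be the conditional mean of $\bt$ given all regressors. It is obtained by replacing $Y_i$ with $\mu(X_i)$ in \eqref{eq:est}. In the terminology of Buja et al.\ (2019), $\bt-\beta$ is the total \emph{estimation offset} (EO), $\bt-\bt(\mathbf X)$ is the noise EO, and $\bt(\mathbf X)-\beta$ is the approximation EO.

\section{Model-Robust CLTs up to the Critical Dimension}\label{sec:clt}

\subsection{The Asymptotic Variance}

From here on, population formulas are written in whitened coordinates. That is, $X$, $\beta$, $b_S$ and $W$ are replaced by $\Sigma^{-1/2}X$, $\Sigma^{1/2}\beta$, $\Sigma^{1/2}b_S$ and $\Sigma^{1/2}W\Sigma^{1/2}$, and $c$ is replaced by the unit vector $a=\Sigma^{-1/2}c$. The recursion \eqref{eq:est} is unchanged by this.

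Put $A=XX'-I$. For a matrix $H$ and a residual $\rho\in\{\delta,\eps,\eta\}$ define
\[
\Phi(H)=\tfrac1N\E[AHA],\qquad \Omega_\rho=\E[\rho^2XX'],\qquad \Delta_\rho=\E[\rho\,(a'X)\,XX'] .
\]
The map $\Phi$ has norm at most $\gamma$ with respect to the Frobenius norm (Lemma~A.1). For $\gamma<1$ we may therefore set
\begin{equation}\label{eq:v}
\boxed{\ v[\rho]=a'\,(\id-\Phi)^{-1}(\Omega_\rho)\,a+\tfrac1N\tr\big\{\Delta_\rho\,(\id-\Phi)^{-1}(\Delta_\rho)\big\}.\ }
\end{equation}
We have $\Omega_\delta=\Omega_\eps+\Omega_\eta$, $\Delta_\eps=0$ and $\Delta_\delta=\Delta_\eta$. Hence $v[\delta]=v[\eps]+v[\eta]$. The usual sandwich variance is $\AV=a'\Omega_\delta a$, and we show in Appendix~A.3 that
\begin{equation}\label{eq:vbounds}
\AV\ \le\ v[\delta]\ \le\ \AV+6\gamma/(1-\gamma).
\end{equation}

\subsection{The Three CLTs and Standard Errors}

We write $F_N\approx\Norm(0,v_N)$ if the difference of the two characteristic functions tends to zero pointwise. The same notation is used for vectors.

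\stmt{Theorem 4:} \emph{Assume $\limsup d/N<3/K$ and (A1)--(A3), and let $F=\sqrt N\,c'(\bt-\beta)$.}

\smallskip\noindent\emph{(a) We have $\E[F]\to0$ and $\E[F^2]-v[\delta]\to0$. If $d/N\to0$, then}
\[
\E\Big[\Big(F-N^{-1/2}\textstyle\sum_i(a'X_i)\,\delta_i\Big)^2\Big]\longrightarrow0 .
\]

\noindent\emph{(b) Under (U1) or (U2),}
\[
\boxed{\begin{aligned}
\sqrt N\,c'\big(\bt-\beta\big)&\approx\Norm(0,v[\delta]),\\
\sqrt N\,c'\big(\bt-\bt(\mathbf X)\big)&\approx\Norm(0,v[\eps]),\\
\sqrt N\,c'\big(\bt(\mathbf X)-\beta\big)&\approx\Norm(0,v[\eta]),
\end{aligned}}
\]
\emph{and the last two are asymptotically independent.}

\smallskip\noindent\emph{(c) Under (U1) or (U2), $\E|\hat v-v[\delta]|\to0$. If also $\liminf\AV>0$, then $\hat v>0$ with probability tending to one, and}
\[
\sqrt N\,c'(\bt-\beta)\big/\sqrt{\hat v}\ \longrightarrow\ \Norm(0,1).
\]

The theorem applies to every sequence of distributions that meets the assumptions. Coverage of the resulting Wald intervals is therefore uniform over classes defined by them. Some special cases follow.
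\begin{itemize}
\item \textbf{Dimension $d=o(N)$.} By \eqref{eq:vbounds}, applied to each residual, the three variances reduce to $a'\Omega_\rho a$. These are the variances of the fixed-$d$ theory.
\item \textbf{Linear response surface.} Here $\Delta_\delta=0$, and dimension only inflates the ``meat'' of the sandwich. For Gaussian regressors and unit noise variance, $v[\delta]=1/(1-(d+1)/N)$, which is the mean squared error of $\sqrt N c'\hat\beta$ for OLS.
\item \textbf{Nonlinear response surface.} The second term of \eqref{eq:v} has no counterpart for fixed $d$. The leading bias of OLS found by Chang, Kuchibhotla and Rinaldo (2023) has mean $-\tr(\Delta_\eta)/N$. Thus the matrix that biases OLS reappears as a source of variance in $\bt$.
\end{itemize}
The second term can be of order one. Take $X=RZ$, with $Z$ standard normal and $R$ an independent bounded scalar with $\E[R^2]=1$. Take $\eta=f(R)\,a'X$ with $f$ bounded and $\E[R^2f(R)]=0$. Then $\Delta_\eta=\E[R^4f(R)]\,(I+2aa')$, and the term is at least $\E[R^4f(R)]^2\,d/(2N)$.

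\section{The Critical Dimension Cannot Be Exceeded}\label{sec:lower}

Let $K\ge3$ and $k_0=K/3$. Let $Z\sim\Norm(0,I_{d-1})$, $B_0\sim\mathrm{Bernoulli}(1/k_0)$ and $\eps\sim\Norm(0,1)$ be independent, and put
\begin{equation}\label{eq:design}
X=\big(1,\ \sqrt{k_0}\,B_0Z'\big)',\qquad Y=\beta'X+\eps .
\end{equation}
Then $\Sigma=I$, and (A1), (A2) and (U1) hold. The sandwich variance of the slope $\beta_1$ is $\AV=1$.

\stmt{Proposition 5:} \emph{In the model \eqref{eq:design}, let $d\ge2$ and $Kd/(3N)\to\gamma_0\in[0,\infty)$. For every estimator $\hat\theta$ and every $t>0$,}
\[
\limsup_{N}\ \inf_{\|\beta\|\le N^2}\Prob\big[\sqrt N\,|\hat\theta-\beta_1|\le t\big]\ \le\ \Prob\Big[\,|\Norm(0,1)|\le t\sqrt{(1-\gamma_0)_+}\,\Big].
\]
\emph{If $\gamma_0<1$, then $v[\delta]\to1/(1-\gamma_0)$, so $\bt_1$ attains the bound.}

\medskip
Two consequences follow. Root-$N$ estimation is impossible once $d/N$ reaches $3/K$. Also, the sandwich variance cannot be attained throughout the class (A1)--(A2) unless $d=o(N)$. The lower bound uses the classical Bayes argument for linear models (compare Mourtada 2022). What is new is that this simple obstruction is the only one, even under arbitrary misspecification. The restriction $K\ge3$ costs nothing, because (A1) forces $K\ge3d/(d+2)$.

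The kurtosis bound cannot be replaced by a bound on leverages. Consider dummy regressors for $d$ equally likely cells, for which $X'\Sigma^{-1}X=d$. If $d\to\infty$ and $N\le\frac12d\log d$, some cell is empty with probability tending to one. The average of unrestricted cell means then cannot be estimated.

\section{Regressors with Arbitrary Conditioning}\label{sec:pilot}

When nothing is known about $\Sigma$ or $\beta$, we reserve $N_0$ observations as a pilot sample. Let $b_\emptyset$ be their OLS estimate and $H_0$ their mean of $X_iX_i'$. Heavy tails can make $H_0$ much too large in a few directions. We therefore downweight points of high leverage, in the manner of Maronna (1976):
\[
H_{t+1}=\frac1{N_0}\sum_{i\le N_0}\min\Big\{1,\ \frac{40Kd}{X_i'H_t^{-1}X_i}\Big\}X_iX_i',\qquad W=\tfrac12H_T^{-1},\quad T=\lceil3\log N_0\rceil .
\]

\stmt{Proposition 6:} \emph{Assume (A1) and (A2). There is a constant $C_K$ such that, if $N_0\to\infty$ and $N_0\ge C_Kd$, the following holds with probability tending to one: the eigenvalues of $\Sigma W$ lie in $[1/4,1]$. Moreover $\|\Sigma^{1/2}(b_\emptyset-\beta)\|=O_P(1)$.}

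\medskip
Take $N_0=\lceil\max(C_Kd,\sqrt N)\rceil$. Given the pilot sample, apply Theorem~4 to the other observations with $\kappa=4$ and $\alpha=1$. This gives the following.

\stmt{Corollary 6:} \emph{Assume (A1), (A2), and (U1) or (U2), with $\Sigma$ and $\beta$ arbitrary. Suppose $\limsup d/N<1/(C_K+K/3)$. Then the conclusions of Theorem~4 hold conditionally on the pilot sample, on an event of probability tending to one, with $N-N_0$ in place of $N$. The procedure is affine equivariant and runs in polynomial time. In particular, for every $d=o(N)$,}
\[
\sqrt N\,c'(\bt-\beta)\approx\Norm(0,\AV),\qquad \hat v-\AV\to0\ \text{ in probability.}
\]

\section{Summary and Outlook}

Treating a linear model as an approximation need not restrict the number of regressors to a small fraction of the sample size. (1)~Root-$N$ inference for a slope is possible exactly up to $d/N=3/K$. (2)~The separation of noise and nonlinearity persists throughout this range. (3)~In proportional dimensions nonlinearity contributes a variance term of a new kind. (4)~The sandwich formula describes the attainable precision precisely when $d=o(N)$.

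Several matters remain open. We have established the constant $3/K$ only under (A3). For arbitrary $\Sigma$, the range in Corollary~6 is optimal only up to a factor depending on $K$. In proportional dimensions we have shown $v[\delta]$ to be optimal for the design \eqref{eq:design}, not for every distribution. We treat one contrast at a time, and unlike several of the works cited we give no Berry--Esseen bound. Finally, the exponent $1/12$ and the constants in the proofs are not optimized, and we make no claim about performance at moderate sample sizes.

\appendix
\section{Proofs}

We work in whitened coordinates. Write $Z_i=(X_i,Y_i)$, $A_i=X_iX_i'-I$ and $g_i=X_i\delta_i$. Both $A_i$ and $g_i$ are centered, and $\E[g_ig_i']\preceq I$. A prime denotes transposition without conjugation, and a star denotes the adjoint. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_2$ for the $L_2$ norm, and $(M)_j=M(M-1)\cdots(M-j+1)$. Constants $C$ may depend on $K$, $q$ and $\alpha$.

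\subsection{Moment Bounds}

\stmt{Lemma A.1:} \emph{Under (A1):}
\begin{itemize}
\item[(i)] \emph{$\E|u'Aw|^2\le K$ for all complex unit vectors $u,w$;}
\item[(ii)] \emph{$\|\E[A\otimes A]\|_F\le Kd\le3D$;}
\item[(iii)] \emph{$\|\E[A\otimes A]\|\le D$, that is, $\|\E[AHA]\|_F\le D\|H\|_F$ for all $H$.}
\end{itemize}

\pf (i) Splitting $u$ into real and imaginary parts gives $\E|u'X|^4\le K$. Hence $\E|u'Aw|^2\le\E|u'X|^2|w'X|^2\le K$.

(ii) The entries of $\E[A\otimes A]$ are those of the covariance matrix of $\mathrm{vec}(XX')$, which is dominated by the second moment matrix. For an independent copy $\tilde X$, the squared Frobenius norm of the latter is
\[
\E(X'\tilde X)^4\le K\,\E\|X\|^4\le K^2d^2 .
\]

(iii) Let $H\succeq0$, and let $G\sim\Norm(0,H)$ be independent of $X$. Then
\[
3\,\E(X'HX)^2=\E(G'X)^4\le K\,\E\|G\|^4=K\{(\tr H)^2+2\|H\|_F^2\}\le K(d+2)\|H\|_F^2 .
\]
For a general real $H$, pass to the absolute value of its symmetric part. It follows that the self-adjoint map $H\mapsto\E[(X'HX)XX']$ has spectrum in $[0,D]$. Since $\E[AHA]=\E[(X'HX)XX']-H$ and $D\ge1$, the claim follows. \done

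Taking $H=I$ in (iii)'s display also gives $3d^2\le Kd(d+2)$, as used in Section~\ref{sec:lower}.

For a random complex matrix $R$, put $w(R)=\|\E[R\otimes\bar R]\|^{1/2}$. We use Haagerup's Cauchy--Schwarz inequality (see Pisier 2003). For jointly distributed $R_1,R_2$ of any shapes,
\begin{equation}\label{eq:haag}
\|\E[R_1\otimes R_2]\|\le w(R_1)\,w(R_2).
\end{equation}
To verify it, take $U,V$ of unit Frobenius norm. By the singular value decomposition, $U=U_1U_2'$ and $V=V_1V_2'$ with $\|U_lU_l^*\|_F=\|V_lV_l^*\|_F=1$. Then
\[
\tr(U^*R_1VR_2')=\tr\{(U_1^*R_1V_1)(U_2^*R_2V_2)'\}.
\]
Now apply Cauchy--Schwarz, using $\E\|U_l^*R_lV_l\|_F^2=\E\tr(U_lU_l^*R_lV_lV_l^*R_l^*)\le w(R_l)^2$.

\subsection{Only Two Permutations Matter}

A \emph{chain} of length $j\ge2$ is a kernel
\[
\zeta(Z_1)'\,G_1A_2G_2\cdots A_{j-1}G_{j-1}\,\xi(Z_j).
\]
Here the $G_l$ are nonrandom complex matrices of norm at most one. The vectors $\zeta,\xi$ are centered, with $\E[\zeta\zeta^*]\preceq KI$ and $\E[\xi\xi^*]\preceq KI$. A chain of length one is a centered scalar with second absolute moment at most $K$. By Lemma~A.1(i), the kernels
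\[
a'G_0A_1G_1\cdots A_{j-1}G_{j-1}\,g_j\qquad\text{and}\qquad a'G_0A_1G_1\cdots G_{j-1}A_j\,u\quad(\|u\|\le1)
\]
are chains. For $s\in\{1,2\}$, an \emph{$s$-chain} of length $j$ is a product of $s$ chains in disjoint arguments with total length $j$.

Let $h$ be an $s$-chain of length $j$ and $\pi$ a permutation, and put $h^\pi=h(Z_{\pi(1)},\dots,Z_{\pi(j)})$. Draw $s$ \emph{red} paths on the vertices $1,\dots,j$ by joining arguments that are adjacent in a chain of $h$. Draw $s$ \emph{blue} paths in the same way for $h^\pi$. Call a vertex \emph{plain} if it has two red neighbors and these are also its blue neighbors. Let $\nu(\pi)$ count the vertices that have two red neighbors but are not plain.

Clearly $\nu(\pi)\le j-s$. If $s=1$, then $\nu(\pi)=0$ exactly when the red and blue paths have the same edges, that is, when $\pi$ is the identity or the reversal.

\stmt{Lemma A.2:} \emph{There is a universal constant $C_0$ such that, for every $s$-chain $h$ of length $j$ and every $\nu\ge0$,}
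\[
\sum_{\pi:\ \nu(\pi)=\nu}\big|\E[h\,\overline{h^\pi}]\big|\ \le\ C_0\,D^j\,d^{-s}\,\big(45\,j\,d^{-1/12}\big)^\nu .
\]

\pf \emph{Step 1: Pieces.} Fix $\pi$ with $\nu(\pi)=\nu$, and call the non-plain vertices \emph{special}. There are at most $\nu+2s$ of them. A \emph{run} is a maximal red interval of plain vertices, and there are at most $\nu+s$ runs. Each run is also a blue interval, attached at both ends to special vertices by double (red and blue) edges. The \emph{pieces} are the runs and the individual special vertices. Their number is at most $2\nu+6$.

A piece with $l$ vertices contributes one red factor to $h$ and one blue factor to $\overline{h^\pi}$. Each factor is one of the following:
\begin{itemize}
\item a product of $l$ independent copies of $A$, separated by contractions;
\item an end vector ($l=1$);
\item a scalar ($l=1$).
\end{itemize}
Different pieces are independent. So $\E[h\overline{h^\pi}]$ is obtained by taking the expected tensor product of the two factors at each piece and summing over the indices on the edges between pieces. Each such edge carries a contraction.

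\smallskip\noindent\emph{Step 2: A bound for any ordering.} Order the pieces in any way, and orient each edge from the earlier piece to the later one. View each factor as a linear map from the tensor product of its incoming edge spaces to that of its outgoing edge spaces. An empty product is $\mathbb C$. A piece with factors $R_1,R_2$ then defines the map $\E[R_1\otimes R_2]$.

Apply these maps in order, each tensored with the identity on the other open edges and followed by the contractions on its outgoing edges. This carries the scalar $1$ to $\E[h\overline{h^\pi}]$. Hence
\begin{equation}\label{eq:sweep}
\big|\E[h\overline{h^\pi}]\big|\le\prod_{\text{pieces}}\|\E[R_1\otimes R_2]\| .
\end{equation}

We claim that a factor $R$ with $l$ vertices that contains $f\in\{0,1,2\}$ chain ends satisfies
\begin{equation}\label{eq:weight}
w(R)^2\le3D^l\,d^{-f/2}.
\end{equation}
For a matrix factor $P$, the matrix $\E[P\otimes\bar P]$ is a product of $l$ copies of $\E[A\otimes A]$ and of contractions. If one edge enters and one leaves, $w^2$ is its operator norm, which is at most $D^l$ by Lemma~A.1(iii). If both edges enter or both leave, $w^2$ is its Frobenius norm, which is at most $3D^l$ by Lemma~A.1(ii) and (iii). For an end vector, $w^2=\|\E[\xi\xi^*]\|_F\le K\sqrt d\le3Dd^{-1/2}$. For a scalar, $w^2\le K\le3D/d$. This proves \eqref{eq:weight}.

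There are $4s$ chain ends in all. By \eqref{eq:haag} and \eqref{eq:weight}, the right side of \eqref{eq:sweep} is at most $3^{2\nu+6}D^jd^{-s}$.

\smallskip\noindent\emph{Step 3: Gains.} Say that a special vertex \emph{gains} if one of its factors is $A$ with one edge entering and one leaving, while the edges of its other factor $R$, if any, all leave or all enter. By transposition we may suppose that they all leave, so that $R$ is a column vector. For a unit vector $u$, Lemma~A.1(i) gives $w(Au)^2\le K\sqrt d$. Then \eqref{eq:haag} gives
\[
\|\E[A\otimes R]\,u\|=\|\E[Au\otimes R]\|\le(3D)^{1/2}d^{-1/4}\,w(R).
\]
So each gaining vertex improves the bound of Step~2 by a factor $d^{-1/4}$.

Now order the pieces uniformly at random, and consider one of the $\nu$ vertices counted by $\nu(\pi)$.
\begin{itemize}
\item Suppose it has fewer than two blue neighbors. It gains if it falls between the two distinct pieces containing its red neighbors. This has probability $1/3$.
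\item Suppose it has two blue neighbors. Then two or four of its edges are not part of a double edge, and they lead to distinct special vertices. A double edge adds zero or two to the in-degree. The in-degree is therefore odd with probability $1/3$ or $2/5$. When it is odd, exactly one color passes through the vertex, and the vertex gains.
\end{itemize}
Some ordering thus has at least $\nu/3$ gaining vertices, and
\[
\big|\E[h\overline{h^\pi}]\big|\le3^{2\nu+6}D^jd^{-s}d^{-\nu/12}.
\]

\noindent\emph{Step 4: Counting.} The permutation $\pi$ is determined by the list of special vertices in the order in which they occur in $\pi(1),\dots,\pi(j)$. Indeed, each run must be inserted between its two red neighbors, and its direction is then forced. The number of such lists is at most $\binom j\nu(\nu+4)!\le24\,(5j)^\nu$. \done

We record the consequences. An $s$-chain is centered in each argument, so terms on different sets of observations are orthogonal. For real weights $\omega(\mathbf i)$ on $j$-tuples of distinct indices, Cauchy--Schwarz then gives
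\begin{equation}\label{eq:weights}
\E\Big|\sum_{\mathbf i}\omega(\mathbf i)\,h(Z_{\mathbf i})\Big|^2\le\sum_{\mathbf i}\omega(\mathbf i)^2\ \sum_\pi\big|\E[h\overline{h^\pi}]\big| .
\end{equation}

Take $N$ so large that $\gamma\le q^5$. We have $D/d\le K$, and hence $\gamma d^{-1/12}\le(\gamma/d)^{1/12}\le(K/N)^{1/12}$. Since $\nu\le j-s$, Lemma~A.2 yields, for $j\le2m$,
\begin{equation}\label{eq:sum}
N^{s-j}\sum_{\nu(\pi)=\nu}\big|\E[h\overline{h^\pi}]\big|\le C\gamma^{j-s}(45jd^{-1/12})^\nu\le C\,q^{5j}\,\theta_N^{\,\nu},
\end{equation}
where $\theta_N=90\,q^{-5}m\,(K/N)^{1/12}\to0$.

Let $U_S[h]$ be the average of $h$ over all tuples of observations drawn from distinct blocks of $S$. Write $U[h]$ when $S$ contains all $M$ blocks. For $j\le 2m$, the number of tuples in $U[h]$ is $(M)_j\ell^j\ge(1-2m/M)^jN^j\ge(qN)^j$. By \eqref{eq:weights} and \eqref{eq:sum}, every $s$-chain of length $j\le2m$ satisfies
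\begin{equation}\label{eq:key}
\boxed{\ \big\|N^{s/2}\,U[h]\big\|_2\le C\,q^{2j}.\ }
\end{equation}

\subsection{Expansion of the Estimator and Proof of Theorem 4(a)}

Define the chains $h_j=(-1)^{j-1}a'A_1\cdots A_{j-1}g_j$. Write $h\otimes\tilde h$ for the product of two kernels in disjoint arguments, and put
\[
F^{J}=\sqrt N\sum_{j\le J}U[h_j],\qquad Q^{J}=N\sum_{j,j'\le J}U[h_j\otimes h_{j'}].
\]
Formula \eqref{eq:vhat} is unchanged when a constant is subtracted from every $c'b_S$. Therefore
\[
\hat v=F^2-Q,\qquad Q=N\ave_{S\cap S'=\emptyset}a'(b_S-\beta)\cdot a'(b_{S'}-\beta).
\]

\stmt{Lemma A.3:} \emph{We have $\E[F]\to0$, and for every fixed $J$,}
\[
\limsup_N\ \big\{\|F-F^J\|_2+\|Q-Q^J\|_2\big\}\le Cq^{2J}.
\]

\pf Put $B=I-W$ and $e=b_\emptyset-\beta$. Let $\bar A_k$ and $\bar g_k$ be the means over block $k$. A step on block $k$ maps an error $x$ to $(B-W\bar A_k)x+W\bar g_k$. Hence, for $|S|=m$, the error $b_S-\beta$ is the average over orderings $(k_1,\dots,k_m)$ of $S$ of
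\[
\sum_{t=1}^m(B-W\bar A_{k_1})\cdots(B-W\bar A_{k_{t-1}})\,W\bar g_{k_t}\ +\ (B-W\bar A_{k_1})\cdots(B-W\bar A_{k_m})\,e .
\]
Multiply out and collect the terms with $j$ random factors. The blocks in their positions form a uniformly distributed $j$-tuple of distinct elements of $S$. Let
\[
R=R(z)=\sum_{t\ge0}z^{t+1}B^tW=z(I-zB)^{-1}W,
\]
and let $[z^m]$ denote the coefficient of $z^m$. We obtain $a'(b_S-\beta)=\sum_{j=0}^mU_S[f_j]$, where $f_0=a'B^me$ and, for $j\ge1$,
\[
f_j=(-1)^{j-1}[z^m]\Big\{\frac{a'RA_1R\cdots A_{j-1}R\,g_j}{1-z}-a'RA_1R\cdots RA_j\,(I-zB)^{-1}e\Big\}.
\]
Each of the two products contains $j$ factors $R$.

Define $r>1$ by $1-1/r=(1-q)/\kappa$. The eigenvalues $\lambda$ of $W$ lie in $[1/\kappa,1]$. So $R$ is analytic near the disk $|z|\le r$, and $R(1)=I$. On the circle $|z|=r$,
\[
\|R(z)\|\le\max_\lambda\frac{\lambda}{\lambda-(1-q)/\kappa}\le\frac1q,\qquad \|(I-zB)^{-1}\|\le\frac\kappa q,\qquad \frac1{|1-z|}\le\frac\kappa{1-q}.
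\]
Compute $[z^m]$ by Cauchy's formula on this circle. The pole at $z=1$ contributes exactly $h_j$. The difference $f_j-h_j$ is an integral of chains of length $j$ against a complex measure. Since $r^{-m}\le N^{-(1-q)L}=N^{-\alpha-2}$ and $\kappa\le N$, this measure has total variation at most
\[
C\kappa N^\alpha r^{-m}q^{-j}\le Cq^{-j}/N .
\]
In addition, $|f_0|\le N^\alpha\exp(-m/\kappa)\le N^{-2}$.

Averaging over $S$, and over disjoint pairs $S,S'$, gives
\[
F=\sqrt N\sum_{j=0}^mU[f_j],\qquad Q=N\sum_{j,j'=0}^mU[f_j\otimes f_{j'}].
\]
In particular $\E[F]=\sqrt Nf_0\to0$. By \eqref{eq:key} with $s=1,2$ and Minkowski's inequality, replacing $f_0$ by $0$ and each $f_j$ by $h_j$ changes these sums by $o(1)$ in $L_2$. The terms with an index above $J$ then contribute at most $Cq^{2J}$, again by \eqref{eq:key}. \done

\noindent\textbf{Proof of \eqref{eq:vbounds} and Theorem 4(a):} Drop the subscript $\delta$ from $\Omega$ and $\Delta$. Put $\sigma_j=\sum_\pi\E[h_jh_j^\pi]$. Different orders are orthogonal, so
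\[
\Var[F^J]=\sum_{j\le J}\frac{N\sigma_j}{(M)_j\,\ell^j}.
\]
For fixed $j$ we have $(M)_j\ell^j/N^j\to1$. By \eqref{eq:sum}, the permutations with $\nu\ge1$ contribute $o(1)$ to $N^{1-j}\sigma_j$. The identity contributes $a'\Phi^{j-1}(\Omega)a$.

For $j\ge2$ there remains the reversal. Put $P=A_2\cdots A_{j-1}$, and note that $\E[g\,(Aa)']=\Delta$. The reversal contributes
\[
N^{1-j}\,\E\tr\big\{P\,g_j(A_ja)'\,P'\,g_1(A_1a)'\big\}=\tfrac1N\tr\{\Delta\,\Phi^{j-2}(\Delta)\}.
\]
Summing both contributions over $j$ gives the series expansion of \eqref{eq:v}.

Lemma~A.1(i) and (A2) give $\|\Phi(aa')\|_F\le K\sqrt d/N$, $\|\Omega\|_F\le\sqrt d$ and $\|\Delta\|_F^2\le Kd$. Since $\Phi$ is self-adjoint with norm at most $\gamma$, each of the two contributions of order $j\ge2$ is at most $(Kd/N)\gamma^{j-2}\le3\gamma^{j-1}$ in absolute value. This proves the upper bound in \eqref{eq:vbounds}. The lower bound holds because $\Phi$ preserves positive semidefiniteness and $(\id-\Phi)^{-1}$ is a positive operator.

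It also follows that $\lim_J\limsup_N|\Var[F^J]-v[\delta]|=0$. With Lemma~A.3 this gives $\E[F^2]-v[\delta]\to0$. If $d/N\to0$, then $\|F^J-F^1\|_2\to0$ for each $J$ by the first inequality in \eqref{eq:sum}. Finally, $F^1=N^{-1/2}\sum_i(a'X_i)\delta_i$. \done

\subsection{Joint Normality and Proof of Theorem 4(b)}

We use the theorem of Peccati and Tudor (2005) in the following form (Nourdin and Peccati 2012, Theorem~6.2.3). Suppose the components of a sequence of random vectors lie in Wiener chaoses of fixed orders, the covariance matrices converge, and each component has a normal limit. Then the vectors have a jointly normal limit.

\stmt{Lemma A.4:} \emph{Assume (U1) or (U2). Fix $J$ and $p$, and let $H_1,\dots,H_p$ be sets of at least $M/2$ blocks, depending on $N$. Then the vector $\big(\sqrt N\,U_{H_l}[h_j]\big)_{l\le p,\,j\le J}$ has bounded covariance matrices $V_N$ and is $\approx\Norm(0,V_N)$.}

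\pf Boundedness follows from \eqref{eq:weights} and \eqref{eq:sum}. Under (U2), the components with $j\ge2$ vanish in $L_2$, and Lindeberg's theorem handles $j=1$. So assume (U1). We pass to subsequences freely.

\smallskip\noindent\emph{Step 1: Finitely many groups.} Fix an integer $t$. Partition the blocks into at most $t+2^p$ groups, each with at most $\lceil M/t\rceil$ blocks, so that every $H_l$ is a union of groups. Delete from $U_{H_l}[h_j]$ the tuples that meet some group twice. There are $O(N^j/t)$ of them, each with weight $O(N^{-j})$. By \eqref{eq:weights} and \eqref{eq:sum}, this changes $\sqrt N\,U_{H_l}[h_j]$ by $O(t^{-1/2})$ in $L_2$.

For a group $x$, put $A^x=N^{-1}\sum_{i\in x}A_i$ and $g^x=N^{-1}\sum_{i\in x}g_i$. What remains is a linear combination, with bounded coefficients, of the finitely many products
\begin{equation}\label{eq:prod}
\sqrt N\,a'A^{x_1}\cdots A^{x_{j-1}}g^{x_j},\qquad x_1,\dots,x_j\ \text{distinct}.
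\end{equation}
Since $t$ is arbitrary, it suffices to prove that these products are jointly asymptotically normal.

\smallskip\noindent\emph{Step 2: Gaussian replacement.} One group at a time, replace $(A^x,g^x)$ by an independent centered Gaussian pair with the same covariance. The covariances of the products \eqref{eq:prod} do not change. Both before and after replacement, for nonrandom $u$,
\[
\E\|A^xu\|^2\le(Kd/N)\|u\|^2\le3\|u\|^2,\qquad \E\|g^x\|^2\le3 .
\]
Condition on all groups except $x$. A fixed linear combination of the products then equals a constant plus
\[
N^{-1/2}\sum_{i\in x}\Big(\sum_lu_l'A_iw_l+y'g_i\Big).
\]
The number of vectors $u_l,w_l,y$ is bounded. They depend only on the other groups and have bounded second moments.

On the event that all their norms are at most $\Lambda$, the summands are iid and centered, and by (U1) their squares are uniformly integrable. By Lindeberg's theorem, the replacement changes the conditional characteristic function by $o(1)$, uniformly on this event. The complementary event has probability $O(\Lambda^{-2})$. So the unconditional characteristic function changes by $o(1)$.

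\smallskip\noindent\emph{Step 3: The Gaussian case.} Now \eqref{eq:prod} is multilinear in $j$ independent Gaussian vectors, so it lies in the $j$th Wiener chaos. By the Peccati--Tudor theorem it suffices to treat one product.

Put $u_0=a$ and $u_l=A^{x_l}u_{l-1}$. Given $u_{j-1}$, the product is centered normal with variance $u_{j-1}'Hu_{j-1}$, where $H=N\,\E[g^{x_j}(g^{x_j})']\preceq I$. We show by induction on $l$ that
\[
\E\big|u_l'Hu_l-\E[u_l'Hu_l]\big|\to0
\]
for every sequence of nonrandom symmetric matrices $H$ of bounded norm. The case $l=0$ is trivial.

Given $u_{l-1}$, the vector $u_l$ is centered Gaussian with covariance at most $(K/N)\|u_{l-1}\|^2I$. The conditional standard deviation of $u_l'Hu_l$ is therefore at most $\sqrt{2d}\,(K/N)\|H\|\,\|u_{l-1}\|^2$, whose mean tends to zero. The conditional mean is $u_{l-1}'\tilde Hu_{l-1}$ with $\tilde H=\E[A^{x_l}HA^{x_l}]$, and $\|\tilde H\|\le3\|H\|$. The induction hypothesis applies to $\tilde H$.

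Thus the conditional variance of the product concentrates at its mean, which proves asymptotic normality. \done

\noindent\textbf{Proof of Theorem 4(b):} By Lemma~A.4, $F^J\approx\Norm(0,\Var[F^J])$. Letting $J\to\infty$ and using Lemma~A.3 gives the first CLT.

Now take $|t_1|,|t_2|\le1$. Then $t_1$ times the noise EO plus $t_2$ times the approximation EO is the total EO for the response $t_1\eps+t_2\mu(X)$, with starting value $t_2b_\emptyset$. This response has target $t_2\beta$ and population residual $t_1\eps+t_2\eta$. It satisfies (A2) and (A3). It also inherits (U1) or (U2), because $\eta^2\le\E[\delta^2|X]$ and conditional expectations preserve uniform integrability. Its variance \eqref{eq:v} equals $t_1^2v[\eps]+t_2^2v[\eta]$. The first CLT and the Cram\'er--Wold device finish the proof. \done

\subsection{Proof of Theorem 4(c)}

By Lemma~A.3 and Appendix~A.3, it suffices to show for fixed $J$ that
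\[
(F^J)^2-Q^J-\Var[F^J]\to0\quad\text{in }L_1 .
\]
Call a set $H$ of $M/2$ blocks a \emph{half}. Put $F_H=\sqrt N\sum_{j\le J}U_H[h_j]$ and $T_H=F_H-F^J$. By symmetry, $\ave_HF_H=F^J$ and $\ave_HF_HF_{H^c}=Q^J$. Hence
\[
(F^J)^2-Q^J=-\ave_H\,T_HT_{H^c}.
\]
The mean of this quantity is $\Var[F^J]$, because $\E[Q^J]=0$. It remains to prove a law of large numbers for the average over halves.

The law of $T_HT_{H^c}$ does not depend on $H$. By Lemma~A.4, $T_H$ is asymptotically normal with matching second moment. So $T_H^2$, and with it $T_HT_{H^c}$, is uniformly integrable over $N$. It therefore suffices to show that $\Var[\ave_H\varphi(T_HT_{H^c})]\to0$ for bounded continuous $\varphi$.

Counting common tuples gives, for halves $H$ and $\tilde H$,
\[
\E[T_HT_{\tilde H}]=\sum_{j\le J}\frac{N\sigma_j}{\ell^j}\Big\{\frac{(|H\cap\tilde H|)_j}{\{(M/2)_j\}^2}-\frac1{(M)_j}\Big\}.
\]
All but a vanishing fraction of pairs satisfy $\big||H\cap\tilde H|-M/4\big|\le M^{2/3}$. For such pairs the term in large braces is $o(M^{-j})$, while $N\sigma_j/\ell^j=O(M^j)$. So the covariance tends to zero, and the same holds when either half is replaced by its complement.

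By Lemma~A.4, along any sequence of such pairs, $(T_H,T_{H^c})$ and $(T_{\tilde H},T_{\tilde H^c})$ are jointly asymptotically normal. Being asymptotically uncorrelated, they are asymptotically independent. Hence the covariance of $\varphi(T_HT_{H^c})$ and $\varphi(T_{\tilde H}T_{\tilde H^c})$ tends to zero uniformly over these pairs, as required.

The studentized CLT now follows from part (b), \eqref{eq:vbounds} and Slutsky's theorem. \done

\subsection{Proof of Proposition 5}

Condition (A1) holds because
\[
\E\big(u_0+\sqrt{k_0}B_0u'Z\big)^4=u_0^4+6u_0^2\|u\|^2+K\|u\|^4\le K(u_0^2+\|u\|^2)^2 .
\]

Set the intercept to zero and give the slopes independent $\Norm(0,N)$ priors. Then $\|\beta\|\le N^2$ with probability tending to one. Only the $n_1$ observations with $B_0=1$ are informative. If $n_1<d$, give the statistician additional observations of this kind, so that there are $n_2=\max(n_1,d)$ in all.

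Let $\mathbf x$ be the column of the first slope and $\mathbf X_-$ the matrix of the other $d-2$ slope columns. The posterior of $\beta_1$ is normal with precision
\[
\Pi=\min_u\big\{\|\mathbf x-\mathbf X_-u\|^2+(1+\|u\|^2)/N\big\}.
\]
Evaluate the right side at the least squares solution $\hat u$. Given $n_2$, the residual sum of squares is distributed as $k_0\chi^2_{n_2-d+2}$, and $\E\|\hat u\|^2=(d-2)/(n_2-d+1)\le d$. Since $k_0n_1/N\to1$ in probability,
\[
\Pi/N\le(1-\gamma_0)_++o_P(1).
\]
Any interval of half-length $t/\sqrt N$ has posterior probability at most $\Prob[\,|\Norm(0,1)|\le t\sqrt{\Pi/N}\,]$, with $\Pi$ held fixed. Taking expectations proves the bound.

For attainment, note that $\Omega_\delta=I$ and $\Delta_\delta=0$. By symmetry $\Phi^j(I)=\mathrm{diag}(x_j,\,y_jI_{d-1})$, where $x_j$ is bounded for fixed $j$ and
\[
Ny_{j+1}=x_j+\{k_0(d+1)-1\}\,y_j .
\]
Hence $y_j\to\gamma_0^j$ for each $j$. Since $y_j\le3\gamma^j$, we get $v[\delta]=\sum_{j\ge0}y_j\to1/(1-\gamma_0)$. Theorem~4 applies with $W=I$, $b_\emptyset=0$ and $\alpha=2$. \done

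\subsection{Proof of Proposition 6}

We use the main theorem of Tikhomirov (2018) for fourth moments. Let $\xi_1,\dots,\xi_n$ be iid centered isotropic vectors in $\mathbb R^d$, with $n\ge2d$ and $\E(u'\xi)^4\le K'$ for all unit $u$. Then, with probability at least $1-1/d$,
\[
\Big\|\frac1n\sum_i\xi_i\xi_i'-I\Big\|\le C(K')\Big\{\frac{\max_i\|\xi_i\|^2}n+\sqrt{\frac dn}\,\Big(1+\log^4\frac nd\Big)\Big\}.
\]

The pilot iteration is affine equivariant, so we may take $\Sigma=I$. Put $\tau=20Kd$. Let $S_1$ and $S_2$ be the pilot second moment matrices of the truncated vectors
\[
X\,1\{\|X\|^2\le\tau\}\qquad\text{and}\qquad X\min\{1,\sqrt\tau/\|X\|\}.
\]
For unit $u$ we have $\E[(u'X)^21\{\|X\|^2>\tau\}]\le Kd/\tau=0.05$. So $\E[S_1]$ and $\E[S_2]$ lie between $0.95\,I$ and $I$. After whitening and multiplication by independent random signs, both truncated vectors are centered and isotropic. Their fourth moments are at most $2K$ and their squared norms at most $2\tau$.

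If $d>N_0^{1/3}$, apply Tikhomirov's theorem with $C_K$ large. Otherwise apply Chebyshev's inequality with $\E\|S_l-\E S_l\|_F^2\le K^2d^2/N_0$. In either case, with probability tending to one,
\[
0.9\,I\preceq S_1\preceq S_2\preceq1.1\,I,\qquad \|H_0\|\le\tr H_0\le N_0^2 ,
\]
the last bound by Markov's inequality. Work on this event.

We have $H_0\succeq S_1$. If $H_t\succeq S_1\succeq I/2$, then every point with $\|X_i\|^2\le\tau$ receives weight one, so $H_{t+1}\succeq S_1$. Every other point receives weight at most $2\tau\|H_t\|/\|X_i\|^2$. Hence
\[
H_{t+1}\preceq S_1+2\|H_t\|(S_2-S_1),\qquad \|H_{t+1}\|\le1.1+0.4\,\|H_t\| .
\]
For large $N_0$ this gives $I/2\preceq H_T\preceq2I$, and so $I/4\preceq W\preceq I$.

Finally, $\|b_\emptyset-\beta\|\le2\|N_0^{-1}\sum_{i\le N_0}g_i\|$ on the same event, and the right side has second moment at most $4d/N_0$. \done

\section*{References}
\small
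\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
\item Agrawalla, B., Balasubramanian, K. and Ghosal, P. (2025). Statistical inference for linear functionals of online least-squares SGD when $t\gtrsim d^{1+\delta}$. arXiv:2510.19734.
\item Alon, N., Yuster, R. and Zwick, U. (1995). Color-coding. \emph{J. ACM} 42, 844--856.
\item Buja, A. et al. (2019). Models as approximations I: Consequences illustrated with linear regression. \emph{Statist. Sci.} 34, 523--544. arXiv:1404.1578.
\item Cattaneo, M. D., Jansson, M. and Newey, W. K. (2018). Inference in linear regression models with many covariates and heteroscedasticity. \emph{J. Amer. Statist. Assoc.} 113, 1350--1361.
\item Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
\item Chang, W., Kuchibhotla, A. K. and Rinaldo, A. (2023). Inference for projection parameters in linear regression: beyond $d=o(n^{1/2})$. arXiv:2307.00795.
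\item Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. Preprint.
\item Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. \emph{Adv. Neural Inf. Process. Syst.} 31.
\item Kuchibhotla, A. K., Rinaldo, A. and Wasserman, L. (2020). Berry--Esseen bounds for projection parameters and partial correlations with increasing dimension. arXiv:2007.09751.
\item Liu, L., Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.
\item Liu, N., Li, C., Gu, Y. and Liu, L. (2026). Stabilized higher-order influence functions: Statistical theory of a class of bilinear forms. arXiv:2607.04743.
\item Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.
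\item Maronna, R. A. (1976). Robust $M$-estimators of multivariate location and scatter. \emph{Ann. Statist.} 4, 51--67.
\item Mourtada, J. (2022). Exact minimax risk for linear least squares, and the lower tail of sample covariance matrices. \emph{Ann. Statist.} 50, 2157--2178.
\item Nourdin, I. and Peccati, G. (2012). \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press.
\item Peccati, G. and Tudor, C. A. (2005). Gaussian limits for vector-valued multiple stochastic integrals. \emph{S\'eminaire de Probabilit\'es XXXVIII}, 247--262.
\item Pisier, G. (2003). \emph{Introduction to Operator Space Theory}. Cambridge University Press.
\item Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2, 335--421.
\item Tikhomirov, K. (2018). Sample covariance matrices of heavy-tailed distributions. \emph{Int. Math. Res. Not.} 2018, 6254--6289. arXiv:1606.03557.
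\item Wang, Q. and Lindsay, B. (2014). Variance estimation of a general $U$-statistic with application to cross-validation. \emph{Statist. Sinica} 24, 1117--1141.
\item White, H. (1980). Using least squares to approximate unknown regression functions. \emph{Internat. Econom. Rev.} 21, 149--170.
\item Zhou, F., Li, P. and Zhang, C.-H. (2021). High-order statistical functional expansion and its application to some nonsmooth problems. arXiv:2112.15591.
\end{list}

\end{document}
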